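\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\MM}{\mathbb M}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\calP}{\mathcal P}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\scal}{Scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{The Yamabe invariant, stratified bordism\\ and a gap theorem for finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that in every dimension $n\ge5$, below a positive threshold $\Lambda_n$, the Yamabe invariant of a closed spin or oriented totally non-spin manifold is determined by its fundamental class in the connective real $K$-homology, respectively the integral homology, of its fundamental group. The threshold is the same for all groups, and is asymptotic to the Yamabe invariant of the sphere as $n\to\infty$. In particular, every such manifold whose class vanishes has Yamabe invariant at least $\Lambda_n$. The proof localizes the Yamabe functional on the boundaries of stratified spaces of arbitrary depth. Together with the recent solution of Gromov's width conjecture, this gives a gap theorem: a totally non-spin manifold with residually finite fundamental group and positive Yamabe invariant has a finite cover whose Yamabe invariant is at least $\Lambda_n$.
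\end{abstract}

\section*{Introduction}
This paper uses stratified spaces to estimate the Yamabe invariants of smooth manifolds. On a Riemannian manifold $(M,g)$ of dimension $n\ge3$, compact or not, set
\begin{equation*}
E_g(u)=\int_M\big(|du|^2+c(n)\scal_g u^2\big)\,dV_g,\qquad
Y(M,g)=\inf_u\frac{E_g(u)}{\|u\|_{p}^2},
\end{equation*}
where $c(n)=\frac{n-2}{4(n-1)}$, $p=\frac{2n}{n-2}$, and $u$ ranges over nonzero Lipschitz functions with compact support. We call $Y(M,g)$ the Yamabe constant. If $M$ is closed, its Yamabe invariant is $\sigma(M)=\sup_gY(M,g)$. This is at most
\[
S_n:=\sigma(S^n)=Y(\R^n)=\tfrac14n(n-2)\vol(S^n)^{2/n},
\]
and it is positive exactly when $M$ has a metric of positive scalar curvature.

For $n\ge5$ there is a general topological theory of the \emph{sign} of $\sigma(M)$. Let $\pi=\pi_1(M)$, and suppose that $M$ is either spin, or else oriented and totally non-spin, which means that its universal cover is not spin. Starting from the surgery theorem of Gromov and Lawson \cite{GL} and Schoen and Yau, the work of Stolz, Jung and F\"uhring \cite{St}, \cite{RS}, \cite{F1} shows that positivity of $\sigma(M)$ depends only on the fundamental class of $M$ in $ko_n(B\pi)$, respectively $H_n(B\pi;\Z)$. Petean \cite{Pe} and Botvinnik and Rosenberg \cite{BR} obtained related results on nonnegativity.

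Much less is known about the \emph{size} of a positive Yamabe invariant. Ammann, Dahl and Humbert \cite{ADH1} proved that, below a dimensional threshold, $\sigma$ does not decrease under surgeries of codimension at least three. They deduced a positive lower bound in each dimension for simply connected manifolds of positive scalar curvature; see \cite{ADH2}, \cite{ADH3}, \cite{ADH4} for explicit estimates. That deduction rests on the finite generation of the bordism group, and gives no bound which is uniform in $\pi$.

Our main result, Theorem~\ref{main}, is a quantitative form of the whole Stolz--Jung theory. We define a constant $\Lambda_n>0$, with
\[
\Lambda_n\ge\Big(1-\frac2{\sqrt n}\Big)\,\sigma(S^n)\qquad\text{for all large }n,
\]
and prove that
\[
\sigma(M)\ge\min\{\sigma(N),\Lambda_n\}
\]
whenever a closed manifold $N\to B\pi$ represents the fundamental class of $M$. There is no hypothesis on $\pi$. So if the class vanishes, which is the basic sufficient condition for positive scalar curvature, then $\sigma(M)\ge\Lambda_n$, and in high dimensions this is almost the largest value possible. It also follows that $\min\{\sigma,\Lambda_n\}$ is a homotopy invariant of oriented totally non-spin manifolds.

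The uniformity in $\pi$ is what allows us to pass to covers. Using the recent theorem \cite{O1} that positive scalar curvature bounds the Urysohn width, we prove in Theorem~\ref{gap} the following alternative for a totally non-spin manifold of dimension $n\ge5$ with residually finite fundamental group. Either every finite cover has $\sigma\le0$, or every sufficiently deep finite cover has $\sigma\ge\Lambda_n$. For several large classes of groups no cover is needed, so that the interval $(0,\Lambda_n)$ contains no Yamabe invariant at all. One should not expect this for all groups: in dimension three, lens spaces have arbitrarily small positive invariants \cite{MWYZ}.

The method is suggested by the work of Akutagawa, Carron and Mazzeo \cite{ACM}, who showed that the optimal Sobolev inequality on a stratified space is governed by the Yamabe constants of its local models. Two manifolds with the same fundamental class need not be bordant, but they differ by boundaries of stratified spaces whose links belong to a finite list depending only on $n$. On the boundary of a neighbourhood of the singular set we construct metrics which, on larger and larger balls, look like products of a Euclidean space with several projective planes. The conformal Laplacians of these models have a spectral gap, and this absorbs the lower order error that localization produces. The global Yamabe constant is then bounded below by the local ones. The loss $2/\sqrt n$ reflects the depth of the stratification, which is at most $\sqrt{n/2}$.

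The topological input is due to Baas, Stolz, Kreck, Jung and F\"uhring, and the existence of \emph{some} metric of positive scalar curvature on such boundaries is proved in \cite{F1}; see also \cite{Ha}. What we add is control of the Yamabe constant. Our results are lower bounds only: we do not compute any new Yamabe invariant exactly, and we do not know the optimal threshold. The recent preprints \cite{O1}, \cite{O2}, \cite{PA} are used only in \S3.3.

\section{The localization principle}
We first explain how lower bounds for the Yamabe functional are assembled from local ones. We then define the constant $\Lambda_n$, estimate it, and show that it is a threshold for surgery.

\subsection{Coercive domains}
\begin{defi}
Let $y>0$, and let $w\ge0$ be a bounded measurable function on a Riemannian manifold $(U,g)$. We say that $U$ is $(y,w)$-coercive if
\[
E_g(u)\ge y\|u\|_p^2\qquad\text{and}\qquad E_g(u)\ge\int_Uwu^2
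\]
for all Lipschitz $u$ with compact support in $U$.
\end{defi}

The next lemma is the usual IMS localization formula, combined with the partition of unity argument in \cite[\S1.2]{ACM}.

\begin{lem}\label{ims}
Let $\{U_a\}$ be a locally finite cover of $U$ by $(y,w)$-coercive open sets. Suppose that $\chi_a$ are Lipschitz functions on $U$, vanishing outside $U_a$, with $\sum\chi_a^2=1$ and $\sum|d\chi_a|^2\le\delta w$ almost everywhere, where $\delta<1$. Then $U$ is $((1-\delta)y,(1-\delta)w)$-coercive.
\end{lem}
\begin{proof}
The two inequalities on $U_a$ apply to $v=\chi_au$, as we see by approximating it by $\operatorname{sign}(v)(|v|-\e)_+$. Since $\sum\chi_a\,d\chi_a=0$,
\begin{equation}\label{imsid}
E(u)=\sum_aE(\chi_au)-\int\sum_a|d\chi_a|^2u^2.
\end{equation}
The last integral is at most $\delta\sum_a\int w(\chi_au)^2\le\delta\sum_aE(\chi_au)$. Hence $E(u)\ge(1-\delta)\sum_aE(\chi_au)$. To finish, use $\sum\chi_a^2=1$ and
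\[
\|u\|_p^2=\Big\|\sum_a\chi_a^2u^2\Big\|_{p/2}\le\sum_a\|\chi_au\|_p^2.\qedhere
\]
\end{proof}

We say that $(V,g)$ is \emph{$\e$-modelled} on a Riemannian manifold $(\MM,g_\MM)$ if there is an open embedding $\iota:V\to\MM$ with
\[
(1+\e)^{-1}g\le\iota^*g_\MM\le(1+\e)g,\qquad|\scal_g-\iota^*\scal_{g_\MM}|\le\e.
\]

\begin{prop}\label{loc}
Given $n,\nu\in\mathbb N$, $K,\lambda>0$ and $\delta\in(0,1)$, there exist $R,\e>0$ with the following property. Suppose that $(U^n,g)$ has a finite open cover $\{U_a\}$ such that
\begin{enumerate}
\item[i)] each point lies in at most $\nu$ of the $U_a$;
\item[ii)] each open ball of radius $R$, for the length metric of $U$, lies in some $U_a$;
\item[iii)] each $U_a$ is $\e$-modelled on a $(y,\lambda)$-coercive manifold with $|\scal|\le K$.
\end{enumerate}
Then $U$ is $((1-\delta)y,(1-\delta)\lambda)$-coercive.
\end{prop}
\begin{proof}
On each model we have $\int(|du|^2+u^2)\le(1+(1+K)/\lambda)E(u)$. Thus the energies of a function supported in $U_a$, computed in $g$ and in the model, agree up to a factor $1+O(\e)$, with a constant depending only on $n,K,\lambda$. The same is true of its $L^2$ and $L^p$ norms. Hence $U_a$ is $((1-C\e)y,(1-C\e)\lambda)$-coercive.

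Put $\psi_a=\min\{1,R^{-1}\dist(\cdot,U\setminus U_a)\}$ and $\chi_a=\psi_a/(\sum_b\psi_b^2)^{1/2}$. By ii) we have $\sum\psi_b^2\ge1$, and so by i)
\[
\sum_a|d\chi_a|^2\le\sum_a|d\psi_a|^2\le\nu R^{-2}.
\]
Now apply Lemma~\ref{ims}, with $R$ large and $\e$ small.
\end{proof}

\subsection{The model spaces}
Let $F$ denote $\CP^2$ or $\HP^2$, with its symmetric metric $g_F$ of sectional curvature between $1$ and $4$. Its scalar curvature $s_F$ equals $24$ or $128$, and its volume is $\pi^2/2$ or $\pi^4/120$. We use two families of $n$-dimensional models.
\begin{enumerate}
\item[I)] $\MM_c=\HH^v_c\times S^m$, where $v+m=n$, $v\ge1$, $m\ge2$ and $0\le c\le1$. Here $S^m$ is the unit sphere and $\HH^v_c=(\R\times\R^{v-1},dt^2+e^{2ct}|dx|^2)$.
\item[II)] $\R^d\times(F,\rho_1^2g_F)\times\dots\times(F,\rho_r^2g_F)$, where $r\ge1$, $2r(r+1)\le n$ and $\min_i\rho_i=1$.
\end{enumerate}
The first family is that of \cite{ADH1}.

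\begin{defi}
For $n\ge5$, the constant $\Lambda_n$ is the infimum of the Yamabe constants of all $n$-dimensional models of types {\rm I} and {\rm II}.
\end{defi}

\begin{prop}\label{const}
We have $\Lambda_n>0$, and every model is $(\Lambda_n,\frac14)$-coercive. Moreover $\Lambda_n\ge(1-2/\sqrt n)S_n$ for all large $n$.
\end{prop}
\begin{proof}
The bottom of the spectrum of the conformal Laplacian on $\MM_c$ is
\[
\tfrac14c^2(v-1)^2+c(n)\big(m(m-1)-c^2v(v-1)\big).
\]
This is affine in $c^2$. It equals $c(n)m(m-1)$ at $c=0$ and $(m-1)^2/4$ at $c=1$, so it is at least $1/4$. The models of type II have $c(n)\scal\ge3$. Thus $E(u)\ge\frac14\|u\|_2^2$ in all cases. All models are complete, with sectional curvature bounded by $4$ in absolute value and injectivity radius at least $\pi/2$. They therefore satisfy the Sobolev embedding $W^{1,2}\subset L^p$ with a constant depending only on $n$, see \cite{He}. This proves the first two assertions.

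For the last one we use the product formula \cite[Theorem 2.3]{ADH2}. If $V$ has dimension $v\ge3$ and $Y(V)\ge0$, put
\[
\theta(V)=\Big(\frac{2\,Y(V)}{\pi e\,v}\Big)^{v/2}.
\]
The formula states that, for two such manifolds $V^v$ and $W^w$,
\[
\theta(V\times W)\ge\theta(V)\theta(W)
\]
provided $c(v+w)(\scal_V+\scal_W)\ge c(v)\scal_V+c(w)\scal_W$. This proviso holds if both scalar curvatures are nonnegative. It also holds for $\HH_c^v\times S^m$, because it is affine in $c^2$, true at $c=0$, and an equality at $c=1$.

By Stirling's formula,
\[
\theta(S^d)=\sqrt{2e}\,\Big(\frac{d-2}{d+1}\Big)^{d/2}e^{-\eta},\qquad0<\eta<\frac1{6(d+1)}.
\]
The middle factor increases from $1/8$ to $e^{-3/2}$ for $d\ge3$, so $\frac14\le\theta(S^d)\le1$. The spaces $\HH_c^d$, including $\R^d$, have Yamabe constant $S_d$. Einstein metrics minimize the Yamabe functional by Obata's theorem, and hence
\[
\theta(\CP^2)=2e^{-2}>\tfrac14,\qquad\theta(\HP^2)=\tfrac1{120}\big(\tfrac{48}{7e}\big)^4>\tfrac14.
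\]
In a model of type II we have $r\le\sqrt{n/2}$, so $d\ge3$ when $n$ is large. Then $\theta\ge4^{-(r+1)}$, and
\[
\frac Y{S_n}\ge16^{-(r+1)/n}\ge1-\frac{\log16}{\sqrt{2n}}-\frac{\log16}n.
\]
Since $\log16<2\sqrt2$, this is the required bound. It remains to show that the models of type I satisfy $Y/S_n\ge1-o(n^{-1/2})$.

If $v,m\ge3$, the product formula gives $Y\ge16^{-2/n}S_n$. If $v=1$ or $c=1$, the model is conformal to an open subset of $S^n$, so $Y\ge S_n$. For the remaining cases we compare different values of $c$ in two ways.

First, as in \cite{ADH4}, $\MM_c$ is homothetic for $c>0$ to $\HH^v_1\times(S^m,c^2g_{S^m})$. On the latter space the volume form is $c^m$ times that of $\MM_1$, and the energy of any function is at least $c^m$ times its energy on $\MM_1$. Thus
\begin{equation}\label{scale}
Y(\MM_c)\ge c^{2m/n}S_n.
\end{equation}
Next suppose that $c\le c_0$ and that $\MM_{c_0}$ has scalar curvature $s_0>0$, so that $\MM_c$ has scalar curvature at least $s_0$. On the slab $\{|t|<\ell\}$ the two warping functions differ by a factor at most $e^{c_0\ell}$. Comparing gradients and volume forms, we find that this slab in $\MM_c$ is $(e^{-2vc_0\ell}Y(\MM_{c_0}),c(n)s_0)$-coercive. The slabs $\{|t-j\ell|<\ell\}$, $j\in\Z$, are all isometric. Apply Lemma~\ref{ims} with $\chi_j=\vartheta(t/\ell-j)$, where
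\begin{equation}\label{cos}
\vartheta(s)=\cos(\pi s/2)\ \text{ for }|s|\le1,\qquad\vartheta(s)=0\ \text{ otherwise}.
\end{equation}
This gives
\begin{equation}\label{slab}
Y(\MM_c)\ge e^{-2vc_0\ell}\Big(1-\frac{\pi^2}{4\ell^2c(n)s_0}\Big)Y(\MM_{c_0}).
\end{equation}

If $v=2$, take $c_0=1$ and $\ell=n^{-2/3}$. Then $s_0=(n-1)(n-4)$, and \eqref{slab} gives $Y/S_n\ge1-O(n^{-2/3})$. If $m=2$, take $c_0=n^{-3}$ and $\ell=n$, so that $s_0\ge1$. Using \eqref{scale} for $c\ge c_0$ and \eqref{slab} for $c\le c_0$, we obtain $Y/S_n\ge1-O(n^{-1}\log n)$.
\end{proof}

\subsection{Surgery}
With a different positive threshold, the next statement is the main result of \cite{ADH1}. With the threshold given by the models of type I, it is known in codimension at least four and for $n\le5$, see \cite{ADH2}, \cite{ADH3}. We need codimension three in high dimensions, so we give a proof. The neck is essentially that of \cite{ADH1}, but localization replaces the blow-up analysis used there.

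\begin{prop}\label{surg}
Let $N$ be a closed manifold of dimension $n\ge5$, and let $N'$ be obtained from $N$ by a surgery of dimension $k$, where $0\le k\le n-3$. Then $\sigma(N')\ge\min\{\sigma(N),\Lambda_n\}$.
\end{prop}
\begin{proof}
If $\sigma(N)\le0$ the threshold plays no role, and this is \cite[Corollary 1.4]{ADH1}. So fix a metric $g$ with $Y(N,g)>0$. Let $W\cong S^k$ be the surgery sphere, $h$ its induced metric, $x$ the distance to $W$, and $m=n-k-1\ge2$. Hardy's inequality in codimension $m+1\ge3$, and the positivity of $Y(N,g)$, give
\begin{equation}\label{hardy}
\int_N\big(|du|^2+u^2+x^{-2}u^2\big)\le C\,E_g(u).
\end{equation}
After an isotopy, the framed tubular neighbourhood is given by the normal exponential map and an orthonormal framing. On it, let $g_0=h+dx^2+x^2g_{S^m}$. This is a smooth metric with $g_0-g=O(x)$. Put
\[
g_\e=g+\zeta(x/\e)(g_0-g),
\]
where the cutoff $\zeta$ equals $1$ near $0$ and is supported in $[0,1)$. Then $|g_\e-g|\le C\e$ and $|\scal_{g_\e}-\scal_g|\le C\e x^{-2}$. By \eqref{hardy}, $Y(N,g_\e)\to Y(N,g)$. After rescaling, we may therefore assume that $g=g_0$ on $\{x\le2\}$.

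Let $\tilde g$ be a conformal metric on $N\setminus W$ which equals $x^{-2}g$ for $x\le1$. With $t=-\log x$,
\[
\tilde g=dt^2+e^{2t}h+g_{S^m}\qquad\text{on }\{t\ge0\}.
\]
By conformal invariance and \eqref{hardy}, there is $\lambda\in(0,\frac18]$ such that $(N\setminus W,\tilde g)$ is $(Y(N,g),\lambda\mathbf1_{\{t\ge0\}})$-coercive.

Fix a smooth function $\phi$ on $[0,4]$ with $0\le\phi'\le1$, such that $\phi(s)=s$ on $[0,2]$ and $\phi$ is constant on $[3,4]$. Put $\phi_T(t)=T\phi(t/T)$. Fix also a metric $\hat h$ on $D^{k+1}$ which is a product $ds^2+h$ near the boundary. We define a metric $g_T$ on $N'$ as follows. Delete $\{t>4T\}$, replace $e^{2t}$ by $e^{2\phi_T(t)}$ for $0\le t\le4T$, and attach the cap
\[
(D^{k+1},e^{2\phi_T(4T)}\hat h)\times S^m.
\]
Let $\tau:N'\to[T,4T]$ be the continuous function which equals $t$ on $\{T\le t\le4T\}$, equals $4T$ on the cap, and equals $T$ elsewhere. Fix $L>0$ and $\delta\in(0,\frac12)$, let $T$ be a large multiple of $L$, and put
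\[
U_j=\{|\tau-jL|<L\},\qquad T/L\le j\le4T/L.
\]
The first of these sets is isometric to a subset of $(N\setminus W,\tilde g)$. We claim that, for large $T$, all the others are $((1-\delta)\Lambda_n,\frac18)$-coercive.

Let $T/L<j<4T/L$, and put $\rho=e^{\phi_T(jL)}\ge e^T$, $c=\phi_T'(jL)$ and $s=t-jL$. On $U_j$ we have
\begin{gather*}
g_T=ds^2+e^{2cs+O(L^2/T)}\rho^2h+g_{S^m},\\
\scal_{g_T}=m(m-1)+e^{-2\phi_T}\scal_h-2k\phi_T''-k(k+1)(\phi_T')^2.
\end{gather*}
The projection $U_j\to(W,\rho^2h)$ is $e^L$-Lipschitz. Given $R$, choose a maximal $e^LR$-separated set in $(W,\rho^2h)$, and pull back the balls of radius $2e^LR$ about its points. This cover of $U_j$ satisfies condition ii) of Proposition~\ref{loc}. As $T\to\infty$, balls of any fixed radius in $(W,\rho^2h)$ become Euclidean, uniformly in $j$. So for large $T$ the multiplicity is bounded in terms of $n$, and for any given $\e$ each member of the cover is $\e$-modelled on $\HH_c^{k+1}\times S^m$. Propositions~\ref{loc} and \ref{const} prove the claim for these $j$. The last set $U_j$ is the product of $S^m$ with a domain in a fixed closed $(k+1)$-manifold, rescaled by $e^{\phi_T(4T)}$. The same argument applies to it, with the model $\R^{k+1}\times S^m$.

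Finally, apply Lemma~\ref{ims} with $\chi_j=\vartheta(\tau/L-j)$, where $\vartheta$ is as in \eqref{cos}, and with $w$ equal to $\lambda$ on $\{t\ge0\}$ and on the cap, and zero elsewhere. For large $T$ this yields
\[
Y(N',g_T)\ge\Big(1-\frac{\pi^2}{4\lambda L^2}\Big)\min\{Y(N,g),(1-\delta)\Lambda_n\}.
\]
Since $\lambda$ does not depend on $L$ or $\delta$, we may let $L\to\infty$ and $\delta\to0$, and then take the supremum over $g$.
\end{proof}

\section{Boundaries of stratified spaces}
We treat two cases at once. In the \emph{oriented case}, $\Omega_*$ is oriented bordism, $\mathcal H_*$ is integral homology and $F=\CP^2$. In the \emph{spin case}, $\Omega_*$ is spin bordism, $\mathcal H_*=ko_*$ and $F=\HP^2$. For a CW complex $X$, the fundamental class defines a homomorphism
\[
\alpha:\Omega_n(X)\longrightarrow\mathcal H_n(X),\qquad[N,f]\longmapsto f_*[N].
\]
The goal of this section is to represent every element of $\ker\alpha$ by a manifold with Yamabe invariant at least $\Lambda_n$. By an \emph{$F$-bundle} we mean a smooth bundle with fibre $F$ whose structure group acts by isometries.

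\subsection{Baas--Sullivan spaces}
In the oriented case, choose closed manifolds $P_i$ of dimension $4i$, $i\ge1$, which are polynomial generators of $\Omega_*/\text{torsion}$. In the spin case, choose $P_i$ of dimension $4i$, $i\ge2$, which together with the K3 surface are polynomial generators of $\Omega_*[\frac12]$. By \cite[Theorem 1.1]{F2} and \cite[\S4]{KS} respectively, we may take each $P_i$ to be the total space of an $F$-bundle $P_i\to Q_i$. We fix such a family $\calP$, and write $P_I=\prod_{i\in I}P_i$ and $Q_I=\prod_{i\in I}Q_i$.

We recall the notion of a $\calP$-manifold from \cite{Ba}; see also \cite[\S2]{Ha}. This is a compact manifold with corners $A$, oriented or spin, whose boundary is a finite union of faces $\partial_0A$ and $\partial_iA$, with compatible product decompositions
\[
\bigcap_{i\in I}\partial_iA\cong A_I\times P_I\qquad(0\notin I).
\]
The face $\partial_0A$ is called the boundary of $A$. Coning off the factors $P_i$ produces a stratified pseudomanifold whose links are joins of distinct $P_i$.

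Compatible collars give continuous functions $t_i:A\to[0,1]$ with $\partial_iA=\{t_i=0\}$, and diffeomorphisms
\begin{equation}\label{collar}
C_I:=\{t_i<1\text{ for all }i\in I\}\cong A_I\times P_I\times[0,1)^I
\end{equation}
whose last coordinates are the $t_i$. For $J\subset I$, the inclusion $C_I\subset C_J$ is the product of the identity of $P_J\times[0,1)^J$ with an open embedding of the other factors into $A_J$. In particular, on $C_J$ all the functions $t_i$ are independent of the $P_J$ coordinate.

The following proposition collects the topology behind the theorem of Stolz and Jung, compare \cite[\S4]{RS} and \cite{F1}.

\begin{prop}\label{top}
Let $\xi\in\Omega_n(X)$ satisfy $\alpha(\xi)=0$. Then
\begin{enumerate}
\item[a)] some odd multiple of $\xi$ is represented by the total space of an $F$-bundle over a closed manifold;
\item[b)] for some $a\ge0$, the class $2^a\xi$ is represented by a closed smooth manifold which is the boundary $\partial_0A$ of a $\calP$-manifold $A\to X$.
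\end{enumerate}
\end{prop}
\begin{proof}
In the spin case, a) is the theorem of Stolz \cite{St}. In the oriented case we deduce it from \cite{F2}. Localize at $2$, let $G=SU(3)\rtimes\Z/2$, and let $\widehat{MSO}$ be the fibre of $MSO\to H\Z$. Passing from a $\CP^2$-bundle to its total space is induced by a map
\[
\hat T:\mathbf A:=MSO\wedge\Sigma^4BG_+\longrightarrow\widehat{MSO}.
\]
By \cite[Theorems 2.2 and 2.3]{F2}, $\hat T$ induces on mod $2$ homology a split surjection of comodules over the dual Steenrod algebra, and the Adams spectral sequence of $\mathbf A$ collapses. Since $MSO$ is a wedge of Eilenberg--Mac\,Lane spectra, so is $\mathbf A$, and by the collapse only suspensions of $H\Z_{(2)}$ and $H\Z/2$ occur in it. All torsion in the integral cohomology of $MSO$, and so of its summand $\widehat{MSO}$, has order $2$. Thus every mod $2$ class on $\widehat{MSO}$ killed by $Sq^1$ has an integral lift. It follows that the algebraic splitting is induced by a map $s:\widehat{MSO}\to\mathbf A$. Then $\hat Ts$ is an isomorphism on mod $2$ homology, hence an equivalence. Smashing with $X_+$ proves a).

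For b), invert $2$. It suffices to know that bordism of $\calP$-manifolds is isomorphic to $\mathcal H_*$, compatibly with $\alpha$. In the oriented case this is the theorem of Baas \cite{Ba}, stated in this form in \cite[\S2]{Ha}. We recall the reason in the spin case.

Let $\mathbf E_1=MSpin$, and let $\mathbf E_j$ represent bordism with singularities $P_2,\dots,P_j$. By \cite{Ba}, $\mathbf E_j$ is the cofibre of multiplication by $P_j$ on $\mathbf E_{j-1}$, and so $\pi_*\mathbf E_j=\Omega_*/(P_2,\dots,P_j)$. The spectrum $KO$ is a colimit of the spectra $\Sigma^{-8i}BO$, whose homology is free and lies in degrees divisible by $4$. Hence $KO_*(\mathbf E_j)=(\mathbf E_j)_*(KO)$ lies in degrees divisible by $4$. By the universal coefficient theorem, a map $\Sigma^{4i}\mathbf E_j\to KO$ is therefore determined by its effect on rational homotopy. Since $\alpha(P_j)=0$, the map $MSpin\to KO$ extends successively over all $\mathbf E_j$. By connectivity these extensions lift to maps $\mathbf E_j\to ko$ extending $\alpha$. They are isomorphisms on homotopy groups in degrees less than $4j+4$, which proves the assertion.
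\end{proof}

\subsection{Adapted metrics}
A connection on an $F$-bundle extends the fibre metric $g_F$ to a symmetric tensor $h^V$ on the total space which vanishes on horizontal vectors.

\begin{defi}
A family of metrics $g_\mu$, $\mu\ge2$, on a closed manifold $N^n$ is adapted if $N$ is covered by finitely many open sets $V$ of the following form. Each $V$ is the fibre product of $r\ge1$ $F$-bundles with connection over a Riemannian manifold $(Z,k)$, where $2r(r+1)\le n$, and
\begin{equation}\label{adapted}
g_\mu=\mu^2k+\sum_{i=1}^r\mu^{2-2\phi_i}h_i^V\qquad\text{on }V.
\end{equation}
Here $\phi_i:Z\to[0,1]$ are smooth functions with $\max_i\phi_i=1$ at every point, and all of these data are independent of $\mu$.
\end{defi}

Placing the cutoff functions in the exponent is a device of Cheeger and Gromov \cite{CG}. It allows a fibre to grow from size $1$ to size $\mu$ while its logarithmic derivative tends to zero.

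\begin{prop}\label{adiab}
If $g_\mu$ is adapted and $n\ge5$, then $\liminf_{\mu\to\infty}Y(N,g_\mu)\ge\Lambda_n$.
\end{prop}
\begin{proof}
Choose compact sets in the bases $Z$ whose preimages still cover $N$. All estimates below are uniform on fixed compact neighbourhoods of these sets.

Write $f_i=(1-\phi_i)\log\mu$ and $b=\dim F$. The projection $(V,g_\mu)\to(Z,\mu^2k)$ is a Riemannian submersion, and O'Neill's formula gives
\begin{multline*}
\scal_{g_\mu}=\sum_ie^{-2f_i}s_F-\mu^{-4}\sum_ie^{2f_i}|\mathcal A_i|^2\\
+\mu^{-2}\Big(\scal_k-2b\sum_i\Delta_kf_i-b\sum_i|df_i|_k^2-b^2\Big|\sum_idf_i\Big|_k^2\Big).
\end{multline*}
Here $\mathcal A_i$ is the O'Neill tensor of the $i$th bundle for the metric $k+h_i^V$. Since $e^{2f_i}\le\mu^2$,
\begin{equation}\label{scalmu}
\scal_{g_\mu}=\sum_ie^{-2f_i}s_F+O(\mu^{-2}\log^2\mu).
\end{equation}

Fix $D\ge1$. Let $z_0$ lie in one of our compact sets, and put $\rho_i=e^{f_i(z_0)}$. Then $1\le\rho_i\le\mu$ and $\min_i\rho_i=1$. On the $k$-ball $B$ of radius $D/\mu$ about $z_0$, use normal coordinates, and trivialize the bundles by radial parallel transport. We have three estimates on $B$:
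\begin{itemize}
\item the metric $\mu^2k$ is Euclidean up to a factor $1+O(D^2/\mu^2)$;
\item $f_i-f_i(z_0)=O(D\mu^{-1}\log\mu)$;
\item the connection forms are $O(D/\mu)$.
\end{itemize}
By the last of these, the horizontal lift of a unit vector for $\mu^2k$ differs from its lift in the trivialization by a vertical vector of $g_\mu$-length $O(\mu\cdot D\mu^{-1}\cdot\mu^{-1})=O(D/\mu)$. Together with \eqref{scalmu}, this shows that for any $\e>0$ and all large $\mu$, the whole preimage of $B$ is $\e$-modelled on
\[
\R^d\times(F,\rho_1^2g_F)\times\dots\times(F,\rho_r^2g_F),
\]
which is a model of type II. This preimage contains the $g_\mu$-ball of radius $D$ about every point over $z_0$, and its image contains the corresponding ball of radius $D$ in the model.

Given $R$, cover $(N,g_\mu)$ by the balls of radius $2R$ about the points of a maximal $R$-separated set. This cover satisfies condition ii) of Proposition~\ref{loc}. Take $D=100R$ above. Then iii) holds for large $\mu$. The models have nonnegative Ricci curvature, so by the Bishop--Gromov inequality i) holds with $\nu$ depending only on $n$. Thus for every $\delta>0$ we have $Y(N,g_\mu)\ge(1-\delta)\Lambda_n$ once $\mu$ is large.
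\end{proof}

\subsection{Representatives with large Yamabe invariant}
We now find adapted metrics in the two situations of Proposition~\ref{top}.

\subsubsection*{Simple edges}
Let $N\to Z$ be an $F$-bundle over a closed manifold. Then $N$ bounds the associated bundle of cones, which has a single edge. For any metric $k$ on $Z$ and any connection, the family $\mu^2k+h^V$ is adapted, with $r=1$ and $\phi_1=1$. Hence
\begin{equation}\label{bundle}
\sigma(N)\ge\Lambda_n.
\end{equation}
For products, the limit of these Yamabe constants was found in \cite{AFP}; see also \cite{ADH3} for the use of bundles.

\subsubsection*{The general case}
\begin{prop}\label{bs}
Let $A\to X$ be a $\calP$-manifold of dimension $n+1\ge6$, whose boundary $\partial_0A$ is a closed smooth manifold, disjoint from the other faces. Then $\partial_0A$ is bordant over $X$ to a closed manifold $N$ which carries an adapted family of metrics.
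\end{prop}
\begin{proof}
We may assume that the collars \eqref{collar} do not meet $\partial_0A$. Choose a smooth function $\psi$ on $[0,1]$ with $\psi(0)=2$, $\psi'<0$ on $[0,\frac12)$ and $\psi=0$ on $[\frac12,1]$. Put
\[
\Psi=\sum_i\psi(t_i),\qquad N=\Psi^{-1}(1).
\]
At each point of $N$, all the $t_i$ are positive and at least one is less than $\frac12$. So $1$ is a regular value, and $\{\Psi\le1\}$ is a smooth bordism over $X$ from $\partial_0A$ to $N$. On $C_I$ the function $\Psi$ is independent of the $P_I$ coordinate, and hence
\[
N\cap C_I=B_I\times P_I
\]
for some manifold $B_I$. For $J\subset I$, the inclusion $N\cap C_I\subset N\cap C_J$ is the product of the identity of $P_J$ with an open embedding $B_I\times P_{I\setminus J}\to B_J$. If $N\cap C_I$ is nonempty and $|I|=r$, then
\begin{equation}\label{depth}
n\ge\dim P_I=\sum_{i\in I}4i\ge2r(r+1).
\end{equation}

Fix a metric $k_i$ on $Q_i$ and a connection on $P_i\to Q_i$, and give $P_i$ the metric $h_i=k_i+h_i^V$. For each nonempty $I$, choose a metric $b_I$ on $B_I$. Let $\beta:[0,1]\to[0,1]$ be smooth, equal to $1$ on $[0,\frac34]$ and supported in $[0,1)$. The functions
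\[
\beta_I=\prod_{i\in I}\beta(t_i)\prod_{j\notin I}(1-\beta(t_j)),\qquad I\ne\emptyset,
\]
form a partition of unity on $N$ subordinate to the sets $C_I$. Define
\[
g=\sum_I\beta_I\Big(b_I+\sum_{i\in I}h_i\Big).
\]
Let $U_J=N\cap\{t_j<\frac34\text{ for all }j\in J\}$. On this set only the terms with $I\supset J$ occur, and each $\beta_I$ is a function on $B_J$. Therefore
\[
g=g_J+\sum_{j\in J}h_j\qquad\text{on }U_J,
\]
where $g_J$ is a metric on an open subset of $B_J$.

Now let $\phi:[0,1]\to[0,1]$ be smooth, equal to $1$ on $[0,\frac12]$ and supported in $[0,\frac23]$. Put $\phi_i=\phi(t_i)$, so that $\max_i\phi_i=1$ on $N$, and set
\[
g_\mu=\mu^2g+\sum_i\big(\mu^{2-2\phi_i}-\mu^2\big)h_i^V.
\]
The $i$th summand is supported in $U_{\{i\}}$, so this is a smooth tensor on $N$. The open sets
\[
V_J=U_J\cap\{t_i>\tfrac23\text{ for all }i\notin J\},\qquad J\ne\emptyset,
\]
cover $N$. Each has the form $B_J'\times P_J$ with $B'_J$ open in $B_J$, so it is a fibre product of $|J|$ $F$-bundles over $Z=B_J'\times Q_J$. On $V_J$, the functions $\phi_i$ vanish for $i\notin J$ and are pulled back from $Z$ for $i\in J$. Thus $g_\mu$ has the form \eqref{adapted} there, with $k=g_J+\sum_{j\in J}k_j$. In particular it is positive definite, and by \eqref{depth} it is adapted.
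\end{proof}

\begin{thm}\label{kernel}
Let $n\ge5$ and let $X$ be any nonempty CW complex. Every element of the kernel of $\alpha:\Omega_n(X)\to\mathcal H_n(X)$ is represented by a closed manifold $N$ with $\sigma(N)\ge\Lambda_n$.
\end{thm}
\begin{proof}
The Yamabe invariant of a disjoint union of manifolds with positive invariants is the minimum of these invariants. Also $\sigma$ does not depend on the orientation or spin structure, and $\sigma(S^n)\ge\Lambda_n$. So the classes which have such a representative form a subgroup. Let $\alpha(\xi)=0$. By Proposition~\ref{top}\,a) and \eqref{bundle}, this subgroup contains an odd multiple of $\xi$. By Propositions~\ref{top}\,b), \ref{bs} and \ref{adiab}, it contains $2^a\xi$ for some $a$. Hence it contains $\xi$.
\end{proof}

\section{Lower bounds for the Yamabe invariant}
Throughout this section, $M$ is a closed connected manifold of dimension $n\ge5$, with fundamental group $\pi$ and classifying map $\gamma:M\to B\pi$.

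\subsection{The main theorem}
\begin{thm}\label{main}
Let $N$ be a closed $n$-manifold, not necessarily connected, and let $f:N\to B\pi$ be continuous. Suppose that either
\begin{enumerate}
\item[a)] $M$ is oriented and totally non-spin, $N$ is oriented, and $f_*[N]=\gamma_*[M]$ in $H_n(B\pi;\Z)$; or
\item[b)] $M$ and $N$ are spin, and $f_*[N]=\gamma_*[M]$ in $ko_n(B\pi)$.
\end{enumerate}
Then
\[
\sigma(M)\ge\min\{\sigma(N),\Lambda_n\}.
\]
In particular, if $\gamma_*[M]=0$, then $\sigma(M)\ge\Lambda_n$.
\end{thm}
\begin{proof}
The class $[M,\gamma]-[N,f]\in\Omega_n(B\pi)$ lies in $\ker\alpha$. By Theorem~\ref{kernel} it is represented by a manifold $N_0$ with $\sigma(N_0)\ge\Lambda_n>0$. Thus $M$ is bordant over $B\pi$ to $N\sqcup N_0$, and $\sigma(N\sqcup N_0)\ge\min\{\sigma(N),\Lambda_n\}$.

The map from $M$ to $BSO\times B\pi$ in case a), or to $BSpin\times B\pi$ in case b), is $2$-connected. Since $n\ge5$, the handle argument of Gromov and Lawson shows that $M$ is obtained from any nonempty manifold in its bordism class by finitely many surgeries of codimension at least three; see \cite{GL} and \cite[\S4]{RS}. Now apply Proposition~\ref{surg} to each surgery. For the last assertion, take $N=S^n$.
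\end{proof}

\begin{cor}
Let $M$ be oriented and totally non-spin.
\begin{enumerate}
\item[a)] If a closed oriented manifold $N$ maps to $M$ with degree one, then $\sigma(M)\ge\min\{\sigma(N),\Lambda_n\}$.
\item[b)] If a closed manifold $M'$ is homotopy equivalent to $M$, then either $\sigma(M')=\sigma(M)$, or both invariants lie in $[\Lambda_n,S_n]$.
\end{enumerate}
\end{cor}
\begin{proof}
For a), compose the given map with $\gamma$. For b), note that $M'$ is also orientable and totally non-spin, and apply a) in both directions.
\end{proof}

\subsection{Conic singularities}
In case a) of Theorem~\ref{main}, the comparison space may itself be singular. Let $(X,g)$ be a compact oriented $n$-dimensional space with isolated conic points, as in \cite{AB} and \cite{ACM}. Thus its regular part $X_0$ carries a conformal metric $\tilde g$ which converges in $C^2$, along the ends, to a cylindrical metric $dt^2+k$ with closed cross-section $(Z,k)$. The Yamabe constant $Y(X,g)$ is that of $X_0$.

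\begin{prop}
Let $M$ be oriented and totally non-spin. Suppose that $Y(X,g)>0$, and that $f:X\to B\pi$ satisfies $f_*[X]=\gamma_*[M]$. Then $\sigma(M)\ge\min\{Y(X,g),\Lambda_n\}$.
\end{prop}
\begin{proof}
We first show that $(X_0,\tilde g)$ is $(Y(X,g),\lambda)$-coercive for some constant $\lambda>0$. The lowest eigenvalue $\lambda_0$ of $-\Delta_k+c(n)\scal_k$ is positive. Otherwise, multiplying its eigenfunction by long cutoffs in $t$ and translating to infinity would give $Y(X,g)\le0$. Hence $E(u)\ge\frac12\lambda_0\|u\|_2^2$ for $u$ supported far out on the ends. Choose $\chi_0^2+\chi_1^2=1$ with $\chi_1$ supported there and $\chi_0$ supported in a compact set $K$. By \eqref{imsid} and $E(\chi_0u)\ge0$,
\[
\tfrac12\lambda_0\|\chi_1u\|_2^2\le E(u)+C\int_Ku^2.
\]
Since $\int_Ku^2\le C\|u\|_p^2\le C'E(u)$, coercivity follows.

Truncate $X_0$ at $t=T+1$, and interpolate on $T\le t\le T+1$ to make the metric cylindrical near the boundary. Join two copies of this manifold by a cylinder of length $2R$, and call the result $N$. It is covered by two open sets, each consisting of one copy and the open cylinder. For large $T$, both are $\e$-modelled on $X_0$. Proposition~\ref{loc} gives $\sigma(N)\ge Y(X,g)$.

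After a homotopy, $f$ sends a neighbourhood of the conic points to the base point. Map $N$ to $B\pi$ by $f$ on the first copy and by the constant map elsewhere. This represents $f_*[X]$, so Theorem~\ref{main} applies.
\end{proof}

\subsection{The gap theorem}
Finally, we combine Theorem~\ref{main} with three recent results, which we use as stated here.
\begin{enumerate}
\item[(W)] For each $n\ge4$ there is $C_n$ such that every complete connected $n$-manifold with $\scal\ge1$ has a continuous map to a simplicial complex of dimension at most $n-2$, all of whose fibres have diameter at most $C_n$ \cite{O1}.
\item[(R)] If $M$ is oriented and has positive scalar curvature, then $\gamma_*[M]=0$ in $H_n(B\pi;\mathbb Q)$ \cite{O2}.
\item[(K)] If $M$ is spin, has positive scalar curvature and $\pi$ is torsion free, then $\gamma_*[M]=0$ in $KO_n(B\pi)$ \cite{PA}.
\end{enumerate}
Theorem~\ref{gap} uses only (W). The passage from width to the fundamental class is an argument of Gromov \cite{Gr}, which we recall.

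\begin{lem}\label{sys}
Let $M$ be oriented, with a metric of scalar curvature at least $1$ in which every loop of length at most $2C_n+3$ is contractible. Then $\gamma_*[M]=0$ in $H_n(B\pi;\Z)$.
\end{lem}
\begin{proof}
Take the map given by (W). By compactness, each point of its image has a neighbourhood whose preimage has diameter less than $C_n+1$. Refining this cover and pulling back, we obtain a finite open cover of $M$ of multiplicity at most $n-1$, by sets contained in balls of radius $C_n+1$. Every loop in such a ball is freely homotopic to a product of loops of length at most $2C_n+3$, and so is contractible in $M$.

Each set of the cover therefore lifts to disjoint copies in the universal cover $\widetilde M$, which are permuted freely by $\pi$. The nerve $\mathcal N$ of the lifted cover has dimension at most $n-2$. The action of $\pi$ on it is free, because the vertices of a simplex lie over distinct sets of the cover. A partition of unity on $M$ gives an equivariant map $\widetilde M\to\mathcal N$. Thus $\gamma$ factors, up to homotopy, through $\mathcal N/\pi$, which has no homology in degree $n$.
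\end{proof}

\begin{thm}\label{gap}
Let $M$ be totally non-spin, with $\pi$ residually finite. Then exactly one of the following holds.
\begin{enumerate}
\item[a)] Every finite cover of $M$ has nonpositive Yamabe invariant.
\item[b)] There is a connected finite cover $M'$ of $M$ such that $M'$ and all its connected finite covers have Yamabe invariant at least $\Lambda_n$.
\end{enumerate}
\end{thm}
\begin{proof}
Suppose that a) fails. After passing to a finite cover, we may assume that $M$ is oriented and has a metric with $\scal\ge1$. Only finitely many conjugacy classes in $\pi$ contain loops of length at most $2C_n+3$. Choose a normal subgroup of finite index which avoids all the nontrivial ones, and let $M'$ be the corresponding cover. Every connected finite cover of $M'$, including $M'$ itself, is totally non-spin and satisfies the hypothesis of Lemma~\ref{sys}. Now b) follows from Theorem~\ref{main}.
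\end{proof}

\begin{cor}
In each of the following cases, either $\sigma(M)\le0$ or $\sigma(M)\ge\Lambda_n$:
\begin{enumerate}
\item[a)] $M$ is oriented and totally non-spin, and $\pi$ is residually a finite $q$-group for two different primes $q$;
\item[b)] $M$ is oriented and totally non-spin, and $H_n(B\pi;\Z)$ is torsion free;
\item[c)] $M$ is spin, and $B\pi$ has a CW model of dimension at most $n+4$.
\end{enumerate}
\end{cor}
\begin{proof}
Assume that $\sigma(M)>0$. By Theorem~\ref{main} it suffices to show that $\gamma_*[M]=0$.

In case a), for each of the two primes we may choose the cover $M'$ in the last proof to have degree a power of $q$. By Lemma~\ref{sys}, this degree annihilates $\gamma_*[M]$. The two degrees are coprime, so the class vanishes. Case b) follows from (R).

In case c), $\pi$ is torsion free, so by (K) the class vanishes in $KO_n(B\pi)$. The cofibre $\mathbf C$ of $ko\to KO$ has homotopy only in degrees at most $-4$. The Atiyah--Hirzebruch spectral sequence then gives $\mathbf C_{n+1}(B\pi)=0$, so $ko_n(B\pi)\to KO_n(B\pi)$ is injective.
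\end{proof}

\end{document}
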